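\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\MI}{\mathbf I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Information Theoretic Limits for Crystallographic Phase Retrieval:\\ A Sharp Threshold without Masks or Oversampling}
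\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The phase problem of crystallography asks for a real signal on a periodic grid of $n$ points, given the moduli of its discrete Fourier transform. The sensing matrix is square and has no randomness. We consider signals with independent entries, a fraction $\eps$ of which are drawn from a density while the others come from a finite set. Sparse signals with $\eps n$ atoms at unknown places are the main example. The data consist of about $n/2$ numbers, so counting parameters suggests a threshold at $\eps=1/2$. We prove that this is the exact threshold for stable recovery, on grids of prime side length in any dimension. If $\eps<1/2$, then on a set of signals of probability $1-o(1)$ the Fourier moduli determine the signal, up to translation, inversion and sign, with a modulus of continuity that does not depend on $n$. Recovery therefore tolerates a constant relative level of noise, even adversarial noise. If $\eps>1/2$, the Bayes risk stays above a positive constant however small the noise level is.
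\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivation}
A diffraction experiment on a crystal records the moduli of the Fourier coefficients of a periodic density. In discrete form, the unknown is a vector $x\in\R^G$ indexed by a periodic grid $G$ with $n$ points, and the data are
\begin{equation}\label{model}
y_k=|\hat x(k)|^2+\sigma w_k ,
\end{equation}
where $\hat x$ is the unitary discrete Fourier transform and $w$ is noise. This is the classical instance of phase retrieval \cite{millane}. The experimenter cannot insert random masks, and periodicity rules out oversampling. Every choice of phases gives a signal with the same data. Recovery must therefore rest on prior knowledge, above all on the fact that the density consists of atoms.

Sharp limits for phase retrieval are known when the sensing matrix is random. Dudeja, Ma and Maleki \cite{dmm} took a Haar matrix with orthonormal columns as a model for Fourier measurements. They proved that no estimator correlates with a complex signal when there are fewer than two measurements per coordinate, that is, less than one measurement per real unknown. They left open what the limits are for highly structured matrices.

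For a crystal the corresponding count is simple. Since $\hat x(-k)=\overline{\hat x(k)}$, there are about $n/2$ distinct measurements, and a signal with $\eps n$ atoms has $\eps n$ unknown amplitudes. This suggests a threshold at $\eps=1/2$. Counting rules of this kind are the traditional feasibility criterion in the subject \cite{ee}, but the count ignores two difficulties. The support is unknown, and exponentially many other supports compete with the true one. Also, exact uniqueness may depend on exponentially many digits of the data, whereas an experiment provides a fixed number.

\subsection{Our main contribution}
We show that neither difficulty moves the threshold. Let $G=(\mathbb Z/p\mathbb Z)^d$, where $d\ge1$ is fixed and $p\to\infty$ through odd primes, and let $n=p^d$. Let $H$ contain one frequency from each pair $\pm k\neq0$, and put $m=|H|=(n-1)/2$. The entries of $x$ are i.i.d.\ with law
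\[
\mu=(1-\eps)\mu_{\rm d}+\eps\mu_{\rm c},\qquad 0<\eps<1 .
\]
Here $\mu_{\rm d}$ has finite support, and $\mu_{\rm c}$ has a bounded density and subgaussian tails. The choice $\mu_{\rm d}=\delta_0$ gives sparse signals. The amplitudes may be positive and nearly equal. Subtracting a constant from $x$ changes only $\hat x(0)$, which we do not use, so we normalize $\mu$ to have mean $0$ and variance $1$.

The moduli are invariant under the group $\cG$ of the $4n$ maps $v\mapsto\pm v(h\pm\cdot)$, $h\in G$. We put
\[
\dist(u,v)=\min_{\gamma\in\cG}\|u-\gamma v\|,\qquad |\hat v|=(|\hat v(k)|)_{k\in H}.
\]
Both $\|x\|$ and $\|\,|\hat x|\,\|$ are of order $\sqrt n$.

\begin{theorem}\label{thm:stable}
Let $\eps<1/2$. For every $\delta>0$ there are a constant $\tau>0$ and compact sets $\cT_n\subset\R^G$ with $\P(x\in\cT_n)\to1$ such that, for all large $n$ and all $u,v\in\cT_n$,
\[
\big\|\,|\hat u|-|\hat v|\,\big\|\le\tau\sqrt n\quad\Longrightarrow\quad \dist(u,v)\le\delta\sqrt n .
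\]
\end{theorem}

Suppose that the moduli are corrupted by an arbitrary vector of norm at most $\tau\sqrt n/2$. By Theorem~\ref{thm:stable}, with probability tending to one, the point of $\cT_n$ that fits the data best has relative error at most $\delta$. The tolerated noise does not shrink as the unit cell grows.

The second theorem shows that the constant $1/2$ is exact. Let $y=(y_k)_{k\in H}$ be given by \eqref{model} with i.i.d.\ standard Gaussian $w_k$. Define the Bayes risk
\[
\mathsf R_n(\sigma)=\inf_{\widetilde x}\ \frac1n\,\E\,\dist\big(x,\widetilde x(y)\big)^2 .
\]

\begin{theorem}\label{thm:risk}
\begin{enumerate}
\item If $\eps<1/2$, then $\lim_{\sigma\to0}\limsup_{n\to\infty}\mathsf R_n(\sigma)=0$.
\item If $\eps>1/2$, then there is $c>0$ such that $\liminf_{n\to\infty}\mathsf R_n(\sigma)\ge c$ for every $\sigma>0$.
\end{enumerate}
\end{theorem}

The transition thus occurs at one measurement per real unknown, as in \cite{dmm}, but now for the Fourier matrix itself. The results are information theoretic. The estimator is not efficient, and we do not compute $\tau$. Our threshold concerns vanishing error, and we make no claim about weak recovery when $\eps>1/2$.

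\subsection{Related Work}
\paragraph{Random sensing matrices}
Weak recovery thresholds were found in \cite{mm} for Gaussian matrices and in \cite{dmm} for Haar matrices. The Bayes risk for Gaussian matrices is computed in \cite{barbier}. Maillard et al.\ \cite{maillard} conjecture a formula for unitarily invariant matrices and prove it in special cases. For linear measurements, Wu and Verd\'u \cite{wv} identified the weight of the continuous part of the prior as the threshold for noise-stable recovery. Theorem~\ref{thm:risk} is an analogue for Fourier moduli.

\paragraph{Masks and oversampling}
Random masks make Fourier phase retrieval tractable \cite{cls}, and \cite{hl} treats the optimal number of masks for PhaseLift. Some algorithms provably behave on structured random matrices as they do on Haar matrices \cite{db}. Without masks, oversampling gives generic uniqueness in dimension at least two \cite{hayes}, although the problem can be badly conditioned \cite{begm}. Neither device is available for a crystal.

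\paragraph{The crystallographic problem}
Bendory and Edidin \cite{be} conjectured that a generic sparse vector is determined by its exact power spectrum for sparsity up to about $n/2$, provided that its support has enough distinct differences. Uniqueness in this range is known when sparsity is taken in a generic basis in place of the standard one \cite{es}. In the standard basis, a common hypothesis is that all differences between atoms are distinct \cite{ranieri}, which allows only $O(\sqrt n)$ atoms. Ghosh and Rigollet \cite{gr} obtain local estimates, near the true signal, for certain symmetric signals with up to $n/\mathrm{polylog}(n)$ atoms. Stability for sparse signals is also the subject of the recent preprint \cite{zz}, whose statements we have not compared with ours in detail. Elser and Eisebitt \cite{ee} proposed an information theoretic criterion for noisy data, and \cite{elb} gives numerical benchmarks. To our knowledge, no earlier result gives global stability that is uniform in $n$ at a positive density of atoms, or locates its threshold.

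\paragraph{Proof Techniques}
We show that two typical signals with close intensities have close tangent spaces in data space, and then that the variations of these tangent spaces agree too. The second fact forces the signals to be related by a symmetry. Studying identifiability through tangent spaces is a classical idea in algebraic geometry \cite{cc}. There it is exact and gives no control in terms of $n$. We replace dimension by entropy, in the spirit of \cite{hs}. B\'ezout's theorem and the choice of a support then each cost $O(n)$, while each direction resolved at scale $r$ is worth $\log(1/r)$. The estimates on the Jacobian are related to asymptotic freeness for Fourier matrices \cite{tulino,af}. We prove them directly, since our Jacobian depends on the support that selects its columns.

\subsection{Notation}
\paragraph{Linear algebra}
We write $\|\cdot\|$ for the Euclidean and Frobenius norms, $\|\cdot\|_{op}$ for the operator norm, and $A^+$ for the pseudoinverse. Vectors indexed by a subset of $G$ are extended by zero. The standard basis of $\R^G$ is $(e_i)$. For $k\in H$, let $\phi_k$ be the $n\times2$ matrix with columns $\sqrt{2/n}\cos(2\pi k\cdot i/p)$ and $\sqrt{2/n}\sin(2\pi k\cdot i/p)$, $i\in G$. These columns and the normalized constant vector form an orthonormal basis of $\R^G$.

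\paragraph{The intensity map}
Define vectors $Q(u,v)$ and $Y(v)$ in $\R^H$ by
\[
Q(u,v)_k=\tfrac12\langle\phi_k^\T u,\phi_k^\T v\rangle,\qquad Y(v)=Q(v,v)=|\hat v|^2 .
\]
Let $J(u)$ be the matrix of $v\mapsto Q(u,v)$, so that $2J(u)$ is the Jacobian of $Y$ at $u$. It is linear in $u$, and
\begin{equation}\label{JJ}
J(u)J(u)^\T=\tfrac12\operatorname{Diag}(Y(u)).
\end{equation}
The submatrix with columns in $S$ is $J_S(u)$.

\paragraph{The signal}
Let $S=\{i:x_i\notin\operatorname{supp}\mu_{\rm d}\}$, $s_i=\mathbf 1_{i\in S}$ and $\Pi=\operatorname{Diag}(s)$. The discrete part of the signal is $\cD=(S,x_{S^c})$. It has entropy $O(n)$, and given $\cD$ the entries of $x_S$ are i.i.d.\ with law $\mu_{\rm c}$. Primes denote the same objects for a second signal $x'$. The variables $\hat x(k)$ are uniformly subgaussian. By the central limit theorem for pairs of frequencies, the empirical law of $Y(x)$ converges in probability to the exponential law of mean one.

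\paragraph{Probability}
Differential entropy is denoted by $h$ and mutual information by $\MI$. The letters $C,c$ denote positive constants that depend only on $\mu$, unless stated otherwise. ``With high probability'' means with probability tending to one.

\subsection{Outline}
Section~\ref{sec:couplings} reduces the positive results to a statement about couplings of two signals. Section~\ref{sec:jacobian} describes the Jacobian of the intensity map at a typical signal. Section~\ref{sec:entropy} turns this description into entropy estimates, which also give the negative result. Section~\ref{sec:lownoise} proves the statement about couplings. The appendices contain the deferred proofs.

\section{Couplings and Bayes Risk}\label{sec:couplings}
The following proposition is the core of the paper. It assumes nothing about the dependence between the two signals.

\begin{proposition}\label{prop:coupling}
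Let $\eps<1/2$. Along any sequence of grids, let $(x,x')$ be a coupling of two vectors with law $\mu^{\otimes G}$. If $\E\|Y(x)-Y(x')\|^2=o(n)$, then $\dist(x,x')^2=o_P(n)$.
\end{proposition}

\begin{lemma}\label{lem:reduction}
Proposition~\ref{prop:coupling} implies Theorem~\ref{thm:stable} and part 1 of Theorem~\ref{thm:risk}.
\end{lemma}
\begin{proof}
Write $\nu=\mu^{\otimes G}$ and consider the closed symmetric set
\[
B_n(\tau)=\big\{(u,v):\ \|\,|\hat u|-|\hat v|\,\|\le2\tau\sqrt n,\ \ \dist(u,v)\ge\delta\sqrt n/2\big\}.
\]
We claim that, for some $\tau>0$ and all large $n$, every coupling of $\nu$ with itself gives $B_n(\tau)$ mass at most $1/4$. Otherwise, along a subsequence, there are $\tau_n\to0$ and couplings that give $B_n(\tau_n)$ larger mass. Restrict each coupling to this set, average it with its transpose, and put the remaining mass on the diagonal. The result is again a coupling of $\nu$ with itself. Under it, Cauchy--Schwarz gives
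\[
\E\|Y(x)-Y(x')\|^2\le\Big(\E\|\,|\hat x|-|\hat x'|\,\|^2\Big)^{1/2}\Big(\E\sum_k(|\hat x(k)|+|\hat x'(k)|)^6\Big)^{1/2}\le C\tau_nn .
\]
But $\dist(x,x')\ge\delta\sqrt n/2$ with probability at least $1/4$, contradicting Proposition~\ref{prop:coupling}.

By Kellerer's duality theorem \cite{kellerer}, the supremum over couplings of the mass of a closed set $B$ equals
\[
\inf\{\nu(A_1)+\nu(A_2):\ B\subset(A_1\times\R^G)\cup(\R^G\times A_2)\}.
\]
Hence there is a compact set $\cT$ with $\nu(\cT)\ge1/2$ and $(\cT\times\cT)\cap B_n(\tau)=\emptyset$. We may assume that $\sum_iv_i^4\le Cn$ on $\cT$.

By concentration of product measures in the Hamming metric, with high probability $x$ differs from a point of $\cT$ in at most $n^{2/3}$ coordinates. Also $\sum_ix_i^4\le Cn$ with high probability. By Cauchy--Schwarz, $x$ is then within distance $Cn^{5/12}$ of $\cT$. Let $\cT_n$ be the closed $n^{0.45}$-neighborhood of $\cT$. Since $v\mapsto|\hat v|$ and $\dist$ are $1$-Lipschitz in each argument, $\cT_n$ satisfies Theorem~\ref{thm:stable}.

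In the model \eqref{model}, put $b_k=\sqrt{\max(y_k,0)}$. Then $\|b-|\hat x|\,\|^2\le\sigma\sum_k|w_k|\le\sigma n$ with high probability. Let $\widetilde x$ minimize $\|b-|\hat v|\,\|$ over $v\in\cT_n$. If $\sigma\le\tau^2/4$, then $\dist(x,\widetilde x)\le\delta\sqrt n$ with high probability. Since $\|\widetilde x\|\le C\sqrt n$, the normalized loss is uniformly integrable, and $\limsup_n\mathsf R_n(\sigma)\le\delta^2$.
\end{proof}

\section{Asymptotic Analysis of the Jacobian}\label{sec:jacobian}
The matrix $J=J_S(x)$ has about $n/2$ rows and $\eps n$ columns. The next proposition says that it has full rank in a quantitative sense. For $\eps<1/2$ it also says that the space normal to its range is spread over all frequencies. This is the only place where the value $1/2$ enters the positive results.

\begin{proposition}\label{prop:jacobian}
Let $J=J_S(x)$, and let $P=\Id-JJ^+$ be the orthogonal projection onto $\ker J^\T\subset\R^H$. The constant $C$ below does not depend on $\eta$.
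\begin{enumerate}
\item If $\eps<1/2$, then for each fixed $\eta\in(0,1)$, $\Tr(J^\T J+\eta)^{-1}\le Cn$ with high probability.
\item If $\eps<1/2$, then $\sum_{k\ne l}P_{kl}^4=o_P(n)$. Moreover, for each $\delta>0$ there is $c_\delta>0$ such that, with high probability, $P_{kk}\ge c_\delta$ for all but $\delta n$ frequencies.
\item If $\eps>1/2$, then for each fixed $\eta\in(0,1)$, $\log\det(JJ^\T+\eta)\ge-Cn$ with high probability.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:jacobian}. Since $\log t\ge-1/t$, part 1 implies $\log\det(J^\T J+\eta)\ge-Cn$ with high probability. Both log determinants are always at least $n\log\eta$. So for fixed $\eta$ and large $n$, the two lower bounds also hold in expectation. By a diagonal argument, if $\eps<1/2$ and $\tau=\tau_n\to0$ slowly enough, then
\begin{equation}\label{slow}
\E\log\det(J^\T J+\tau)\ge-Cn .
\end{equation}

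\section{The Entropy Method}\label{sec:entropy}
Let $(x,x')$ be as in Proposition~\ref{prop:coupling}. Choose $\tau=\tau_n\to0$ such that
\[
\E\|Y(x)-Y(x')\|^2\le\tau^2n .
\]
We are free to enlarge $\tau$, so we assume \eqref{slow}. Write $X=(x,x')$, $J=J_S(x)$ and $J'=J_{S'}(x')$. For $V=(v,v')$ define
\[
L(V)=[\,J_S(v),\ -J_{S'}(v')\,],
\]
a linear map from $\R^S\times\R^{S'}$ to $\R^H$. In particular $L(X)=[J,-J']$.

We examine the coupling at a scale $r$. Given $X$, let $g$ and $g'$ be independent standard Gaussian vectors on $S$ and $S'$. Set
\[
\cW=(\cD,\ \cD',\ x+rg,\ x'+rg').
\]
Let $\widetilde X$ be a copy of $X$ that is conditionally independent of $X$ given $\cW$. Define
\begin{equation}\label{Vdef}
V=(v,v')=\frac{\widetilde X-X}{r},\qquad \Sigma=\Cov(V\mid X,\cW)=\begin{bmatrix}\Sigma_{11}&\Sigma_{12}\\ \Sigma_{21}&\Sigma_{22}\end{bmatrix},
\end{equation}
with blocks indexed by $S$ and $S'$. The vector $V$ is the difference of $(g,g')$ and a vector with the same law. Hence each Fourier coefficient of $v$ and of $v'$ has bounded moments of every order.

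\begin{proposition}\label{prop:local}
Let $\eps<1/2$ and $\sqrt\tau\le r\le1$. Then
\[
\E\Tr\Sigma\le Cn,\qquad \E\log\det\Sigma_{11}\ge-Cn,\qquad \E\|L(X)\Sigma^{1/2}\|^2\le Cr^2n .
\]
\end{proposition}

The second bound says that $x$ can still move in almost every direction once $x'$ is known to accuracy $r$. The third says that $x'$ must follow each such move. The same entropy calculation gives the negative result.

\begin{proposition}\label{prop:converse}
Part 2 of Theorem~\ref{thm:risk} holds.
\end{proposition}

Both propositions are proved in Appendix~\ref{app:entropy}.

\section{Low Noise Asymptotics}\label{sec:lownoise}
We now prove Proposition~\ref{prop:coupling}, keeping the notation of Section~\ref{sec:entropy}. Our matrices have a few very large or very small singular values. To disregard them we use convergence in measure, a standard notion in noncommutative integration.

\begin{definition}
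A sequence of random matrices with $O(n)$ rows and columns is \emph{tight} if for each $\delta>0$ there is $B$ such that, for large $n$, with probability at least $1-\delta$ at most $\delta n$ singular values exceed $B$. It is \emph{negligible} if for each $\delta>0$, with high probability at most $\delta n$ singular values exceed $\delta$. We write $A\approx A'$ if $A-A'$ is negligible.
\end{definition}

We use three elementary facts, which follow from the Weyl inequalities for singular values, Markov's inequality and uniform integrability respectively.
\begin{enumerate}
\item[(F1)] Sums and products of tight sequences are tight. Sums of negligible sequences are negligible, and so is the product of a tight and a negligible sequence, in either order.
\item[(F2)] If $\E\|A\|^2\le Cn$, then $A$ is tight. If $\|A\|^2=o_P(n)$, then $A\approx0$.
\item[(F3)] If $A\approx0$ and $\E\Tr(A^\T A)^2\le Cn$, then $\E\|A\|^2=o(n)$.
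\end{enumerate}

By \eqref{JJ}, the matrices $J$, $J'$ and $L(V)$ are tight. By Proposition~\ref{prop:jacobian}(1), with high probability at most $C\eta n$ eigenvalues of $J'^\T J'$ lie below $\eta$. Thus $J'^+$ is tight and $J'^+J'\approx\Id$. By Proposition~\ref{prop:local}, $\Sigma$ is tight and the eigenvalues of $\Sigma_{11}$ satisfy $\E\sum_i(\lambda_i-\log\lambda_i)\le Cn$. Thus $\Sigma_{11}^{-1}$ is tight. Put
\[
P'=\Id-J'J'^+,\qquad \Lambda=J'^+J .
\]
Both are functions of $X$ alone, and $\Lambda$ is tight.

\begin{lemma}[The tangent spaces agree]\label{lem:first}
The matrix $\tau^{-1/2}P'J=\tau^{-1/2}(J-J'\Lambda)$ is tight.
\end{lemma}
\begin{proof}
Take $r=\sqrt\tau$ in Proposition~\ref{prop:local}. Then $r^{-1}L(X)\Sigma$ is tight. Its first block column is $r^{-1}(J\Sigma_{11}-J'\Sigma_{21})$. Multiply this by $P'$ on the left and by $\Sigma_{11}^{-1}$ on the right.
\end{proof}

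Let $E=(\Id+\Lambda^\T\Lambda)^{-1/2}$ and $N=\left[\begin{smallmatrix}E\\ \Lambda E\end{smallmatrix}\right]$. Then $N$ is an isometry from $\R^S$ onto the graph of $\Lambda$, and $K=NN^\T$ is the orthogonal projection onto this graph. Both $E$ and $E^{-1}$ are tight. We write $\E_K$ for the expectation, at fixed $X$, over independent vectors $Z_1,Z_2\sim\mathcal N(0,K)$.

\begin{lemma}[Their variations agree]\label{lem:second}
We have $\E_K\|P'L(Z_1)Z_2\|^2=o_P(n)$.
\end{lemma}
\begin{proof}
Take $r=\tau^{1/4}$ in \eqref{Vdef}. The pair $\widetilde X$ has the same law as $X$ and the same sets $S,S'$. Its matrices are $J+rJ_S(v)$ and $J'+rJ_{S'}(v')$. Lemma~\ref{lem:first} for $\widetilde X$ gives tight matrices $\widetilde\Lambda$ and $A$ with
\begin{equation}\label{tilde}
J+rJ_S(v)=\big(J'+rJ_{S'}(v')\big)\widetilde\Lambda+r^2A .
\end{equation}
In particular $J\approx J'\widetilde\Lambda$. Applying $J'^+$ gives $\widetilde\Lambda\approx\Lambda$. Now apply $P'/r$ to \eqref{tilde}. We have $P'J'=0$, and $P'J/r^2$ is tight by Lemma~\ref{lem:first}. Therefore
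\[
P'\big(J_S(v)-J_{S'}(v')\Lambda\big)\approx0,\qquad\text{and so}\qquad P'L(V)N\approx0 .
\]
By \eqref{JJ} and the moment bounds on $V$, (F3) applies and gives $\E\|P'L(V)N\|^2=o(n)$.

At fixed $X$, the map $Z\mapsto\|P'L(Z)N\|^2$ is a nonnegative quadratic form. Its matrix $\mathfrak q$ satisfies $\|\mathfrak q\|_{op}\le1$, by \eqref{JJ}. Averaging over $V$ given $(X,\cW)$ shows that
\begin{equation}\label{qS}
\|\mathfrak q^{1/2}\Sigma^{1/2}\|^2=o_P(n).
\end{equation}
The quantity in the lemma equals $\|\mathfrak q^{1/2}N\|^2$, so it remains to replace $\Sigma^{1/2}$ by $N$.

Write $\Sigma^{1/2}=\left[\begin{smallmatrix}T_1\\T_2\end{smallmatrix}\right]$. Proposition~\ref{prop:local} gives $JT_1\approx J'T_2$, and hence $T_2\approx\Lambda T_1$. The matrix $M=T_1^\T\Sigma_{11}^{-1}E$ is tight and $T_1M=E$. It follows that $\Sigma^{1/2}M\approx N$. Given $\delta>0$, there is thus a constant $B$ with the following property. With probability at least $1-\delta$, there is a projection $\Theta$ of corank at most $\delta n$ such that $\|M\Theta\|_{op}\le B$ and $\|(\Sigma^{1/2}M-N)\Theta\|_{op}\le\delta$. On this event,
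\[
\|\mathfrak q^{1/2}N\|\le B\|\mathfrak q^{1/2}\Sigma^{1/2}\|+\delta\sqrt n+\sqrt{\delta n}.
\]
Now use \eqref{qS} and let $\delta\to0$.
\end{proof}

Call an orthogonal matrix $U$ on $\R^G$ a \emph{phase change} if it fixes the constants and acts on the range of each $\phi_k$ by a rotation or a reflection. A phase change satisfies $Q(Uu,Uv)=Q(u,v)$.

\begin{lemma}[The signals differ by a phase change that respects the supports]\label{lem:U}
There is a phase change $U$, depending on $X$, such that
\[
\|(\Id-\Pi')U\Pi\|^2=o_P(n),\qquad \|x'-Ux\|^2=o_P(n).
\]
\end{lemma}
\begin{proof}
For $Z=(z,z')\sim\mathcal N(0,K)$, let $K^{kl}$ be the $4\times4$ covariance between $(\phi_k^\T z,\phi_k^\T z')$ and $(\phi_l^\T z,\phi_l^\T z')$. Since $K$ is a projection, $\sum_l\|K^{kl}\|^2\le4$. Let $D=\operatorname{Diag}(1,1,-1,-1)$. The vector $L(Z_1)Z_2=Q(z_1,z_2)-Q(z_1',z_2')$ has covariance
\[
\Xi_{kl}=\tfrac14\sum_{a,b=1}^4D_{aa}D_{bb}(K^{kl}_{ab})^2,\qquad\text{so that}\qquad\sum_l|\Xi_{kl}|\le1 .
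\]
Lemma~\ref{lem:second} says that $\sum_{k,l}P'_{kl}\Xi_{kl}=o_P(n)$. By H\"older's inequality and Proposition~\ref{prop:jacobian}(2), the terms with $k\neq l$ contribute at most
\[
\Big(\sum_{k\ne l}P_{kl}'^4\Big)^{1/4}\Big(\sum_{k,l}|\Xi_{kl}|^{4/3}\Big)^{3/4}=o_P(n).
\]
The diagonal terms are nonnegative, $\Xi_{kk}\le1$, and $P'_{kk}\ge c_\delta$ for all but $\delta n$ frequencies. Therefore
\begin{equation}\label{iso}
\sum_k\Xi_{kk}=\frac14\sum_k\big\|(K^{kk})^{1/2}D(K^{kk})^{1/2}\big\|^2=o_P(n).
\end{equation}

If a term of \eqref{iso} vanishes, then every vector $(a,b)\in\R^2\times\R^2$ in the range of $K^{kk}$ has $\|a\|=\|b\|$. This range then lies in the graph of some $O\in\mathrm O(2)$. The matrices $K^{kk}$ belong to a compact set. So, by continuity,
\[
\min_{O\in\mathrm O(2)}\E_K\|\phi_k^\T z'-O\phi_k^\T z\|^2
\]
is bounded and tends to zero uniformly as $\Xi_{kk}\to0$. Let $U$ be the phase change made of the minimizers. By \eqref{iso}, $\E_K\|z'-Uz\|^2=o_P(n)$, since the zero frequency contributes $O(1)$.

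Let $\iota,\iota'$ be the inclusions of $\R^S,\R^{S'}$ in $\R^G$. We have shown that $\|(\iota'\Lambda-U\iota)E\|^2=o_P(n)$, so $\iota'\Lambda\approx U\iota$. Hence $(\Id-\Pi')U\iota\approx0$, and (F3) gives the first claim. Next,
\[
J_S(x)\approx J'\Lambda=J(x')\iota'\Lambda\approx J(x')U\iota=J_S(U^\T x').
\]
Put $u=x-U^\T x'$. Then $J_S(u)\approx0$ and $Y(u)\le2Y(x)+2Y(x')$ entrywise, so $\|J_S(u)\|^2=o_P(n)$ by (F3). By Hoeffding's inequality, with high probability $\phi_k^\T\Pi\phi_k\succeq(\eps/2)\Id$ for all $k$. On this event,
\[
\|J_S(u)\|^2=\tfrac14\sum_k(\phi_k^\T u)^\T(\phi_k^\T\Pi\phi_k)(\phi_k^\T u)\ge\tfrac\eps8\big(\|u\|^2-\hat u(0)^2\big).
\]
Since $\hat u(0)=O_P(1)$, the second claim follows.
\end{proof}

The last step uses the irregularity of a random support. It is proved in Appendix~\ref{app:support}.

\begin{lemma}[Only symmetries respect the supports]\label{lem:support}
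If a random phase change $U$, with any dependence on $X$, satisfies $\|(\Id-\Pi')U\Pi\|^2=o_P(n)$, then $\min_{\gamma\in\cG}\|U-\gamma\|^2=o_P(n)$.
\end{lemma}

\begin{corollary}
Proposition~\ref{prop:coupling} and Theorems~\ref{thm:stable} and~\ref{thm:risk} hold.
\end{corollary}
\begin{proof}
Take $U$ and $\gamma$ from Lemmas~\ref{lem:U} and~\ref{lem:support}. The matrix $U-\gamma$ is block diagonal in frequency, with blocks of operator norm at most $2$. By Cauchy--Schwarz,
\[
\|(U-\gamma)x\|^2\le C\,\|U-\gamma\|\Big(\sum_{k\in G}|\hat x(k)|^4\Big)^{1/2}=o_P(n).
\]
Hence $\|x'-\gamma x\|^2=o_P(n)$, which proves Proposition~\ref{prop:coupling}. The theorems follow from Lemma~\ref{lem:reduction} and Proposition~\ref{prop:converse}.
\end{proof}

\section{Conclusions and Future Work}
For random signals on grids of prime side length, the crystallographic phase problem can be solved with vanishing error in the low noise limit below the counting threshold, and it cannot be solved in this sense above it. Several questions remain.

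\paragraph{Efficient Algorithms}
The proof gives no algorithm. The benchmarks in \cite{elb} suggest that a positive density of atoms is computationally hard. It would be interesting to prove such a gap.

\paragraph{Purely Discrete Signals}
We need $\eps>0$, because entropy is gained at small scales only from the continuous entries. Binary signals are not covered, and neither is the transition predicted for them in \cite{ee}.

\paragraph{The Risk at a Given Noise Level}
We do not know whether the Bayes risk at fixed $\sigma$ agrees with the replica prediction for Haar matrices \cite{maillard}. The case $\eps=1/2$, composite side lengths, and data of limited resolution are also left open.

\appendix
\section{Proofs from Section~\ref{sec:jacobian}}\label{app:jacobian}
It will be useful to delete some rows at random. Fix $\kappa\in(0,1]$, and let $(\theta_k)_{k\in H}$ be i.i.d.\ Bernoulli$(\kappa)$ variables, independent of $x$. Let $F$ consist of the rows of $J(x)$ with $\theta_k=1$, and let $F_S$ be its submatrix with columns in $S$. With $\xi_k=\phi_k^\T x$, put
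\[
B=F^\T F=\tfrac14\sum_{k\in H}\theta_k\,\phi_k\xi_k\xi_k^\T\phi_k^\T .
\]
A \emph{word} is a product of a fixed number of factors, each equal to $\Pi$ or $B$. In this appendix, constants may depend on $\kappa$.

\subsection{Entries of Words}
We write $A\prec a_n$ if $\|A\|_{L^q}\le n^{o(1)}a_n$ for every fixed $q$, uniformly in the indices involved. We have $\max_i|x_i|\prec1$ and $\max_k\|\xi_k\|\prec1$. Hence $\|W\|_{op}\prec1$ for every word $W$.

The entries of $W$ are polynomials of bounded degree in the independent variables $(s_j,x_j)$ and $\theta_k$. These variables have fixed laws with all moments finite. By hypercontractivity \cite{moo}, every $L^q$ norm of such a polynomial is at most a constant, independent of $n$, times its $L^2$ norm.

\begin{lemma}\label{lem:words}
Let $W$ be a word. For $i\ne j$ in $G$ and $k\ne l$ in $H$,
\[
e_i^\T W\phi_k\prec n^{-1/2},\qquad W_{ij}\prec n^{-1/2},\qquad \phi_k^\T W\phi_l\prec n^{-1/2}.
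\]
Moreover, $\E\operatorname{Var}(W_{ii}\mid s_i)\le n^{-1+o(1)}$.
\end{lemma}
\begin{proof}
An invertible affine map of $G$ preserves the law of $x$ and permutes the pairs $\pm k$. So the law of $W$ is invariant under conjugation by such maps. A translation rotates each $\phi_k$ within its plane. Thus the law of $\|e_i^\T W\phi_k\|$ does not depend on $i$, while $\sum_i\|e_i^\T W\phi_k\|^2\prec1$. This gives the first bound in $L^2$, and hypercontractivity gives it in $L^q$. The second bound follows in the same way, because the affine group is transitive on pairs of distinct points. This is where we use that $p$ is prime.

For the remaining claims, fix unit vectors $a,b$ and apply the Efron--Stein inequality to $a^\T Wb$. Regard it as a polynomial in the formal variables $s_j,x_j,\theta_k$, and expand the effect of resampling by Taylor's formula. All increments are $\prec1$. We have $\partial_{s_j}\Pi=e_je_j^\T$, and in operator norm $\partial_{x_j}B\prec n^{-1/2}$ and $\partial_{x_j}^2B\prec n^{-1}$. Below, $W_1$ and $W_2$ denote words strictly shorter than $W$. There are five kinds of terms.
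\begin{enumerate}
\item Terms with derivatives only in $s_j$ are bounded, up to a factor $\prec1$, by $|a^\T W_1e_j|\,|e_j^\T W_2b|$.
\item Terms with derivatives in $\theta_k$ are bounded in the same way by $\|a^\T W_1\phi_k\|\,\|\phi_k^\T W_2b\|$.
\item A term with one derivative in $x_j$ and no other derivative has the form $\sum_ke_j^\T\phi_kc_k$. Here $c_k$ does not depend on $j$, and $\|c_k\|\le\|\xi_k\|\,\|a^\T W_1\phi_k\|\,\|\phi_k^\T W_2b\|$. By Parseval's identity, its squares sum over $j$ to $\sum_k\|c_k\|^2$.
\item Terms of order at least two in $x_j$ are $\prec n^{-1}$.
\item Terms of order one in $x_j$ and at least one in $s_j$ are bounded, up to a factor $\prec1$, by $n^{-1/2}(|a^\T W_1e_j|+|e_j^\T W_2b|)$.
\end{enumerate}
The squares of the terms of kinds 4 and 5 have sum $\prec n^{-1}$. Up to factors $\prec1$, the Efron--Stein sum is therefore bounded by $n^{-1}$ plus finitely many expressions
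\begin{equation}\label{ES}
\sum_{j\in G}|a^\T W_1e_j|^2|e_j^\T W_2b|^2+\sum_{k'\in H}\|a^\T W_1\phi_{k'}\|^2\|\phi_{k'}^\T W_2b\|^2 .
\end{equation}

Take $a=b=e_i$ and condition on $s_i$. This removes the term $j=i$ from the first sum. By the first two bounds of the lemma, \eqref{ES} is then $\prec n^{-1}$. This proves the variance bound.

We prove the third bound by induction on the length of $W$, starting from the empty word. Take $a$ and $b$ to be columns of $\phi_k$ and $\phi_l$. The first sum in \eqref{ES} is $\prec n^{-1}$. By induction, the terms $k'=k,l$ of the second sum are $\prec n^{-1}$ and the others are $\prec n^{-2}$. Finally, translation by $h$ multiplies $\phi_k^\T W\phi_l$ on the two sides by rotations with angles $\pm2\pi k\cdot h/p$ and $\pm2\pi l\cdot h/p$. Since $k\ne\pm l$, averaging over $h$ gives $\E\,\phi_k^\T W\phi_l=0$. Hypercontractivity completes the induction.
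\end{proof}

\subsection{Proof of Proposition~\ref{prop:jacobian}}
Fix $\eta\in(0,1)$ and define
\[
M=F\Pi F^\T=F_SF_S^\T,\qquad \Gamma=(M+\eta)^{-1},\qquad \Omega=F^\T\Gamma F .
\]
By \eqref{JJ}, $M\preceq FF^\T$, which is diagonal with entries $Y(x)_k/2$. Hence $\E\Tr e^{4aM}\le Cn$ for a small constant $a>0$. By the classical weighted Weierstrass theorem, for every $\delta>0$ there is a polynomial $f$ with
\begin{equation}\label{poly}
|(\lambda+\eta)^{-1}-f(\lambda)|\le\delta e^{a\lambda}\qquad\text{for all }\lambda\ge0 .
\end{equation}

\paragraph{The diagonal of $\Omega$}
The matrix $F^\T f(M)F$ is a linear combination of words. By \eqref{poly},
\[
\E\sum_i\big|\Omega_{ii}-(F^\T f(M)F)_{ii}\big|\le\delta\,\E\|FF^\T\|\,\|e^{aM}\|\le C\delta n .
\]
Since $\delta$ is arbitrary, Lemma~\ref{lem:words} and translation invariance give deterministic numbers $\omega_0,\omega_1\ge0$, depending on $n$ and $\eta$, such that $\E|\Omega_{ii}-\omega_{s_i}|\to0$.

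Changing $s_i$ from $0$ to $1$ with $F$ held fixed changes $\Omega_{ii}$ into $\Omega_{ii}/(1+\Omega_{ii})$, by the Sherman--Morrison formula. Redrawing $x_i$ from its new conditional law changes $F$ by $\prec n^{-1/2}$ in operator norm. For fixed $\eta$, this changes $\Omega_{ii}$ by $\prec n^{-1/2}$. Thus $\omega_1=\omega_0/(1+\omega_0)+o(1)$. Summing $\Omega_{ii}$ over $S$ and over $G$, we get
\begin{align}
\Tr(M\Gamma)&=\eps n\,\frac{\omega_0}{1+\omega_0}+o_P(n),\label{tr1}\\
\frac12\sum_{k:\,\theta_k=1}Y(x)_k\,\Gamma_{kk}&=(1-\eps)n\,\omega_0+\eps n\,\frac{\omega_0}{1+\omega_0}+o_P(n).\label{tr2}
\end{align}

\paragraph{Part 1}
We prove the bound for $F_S$ whenever $\eps<\kappa/2$. The matrix $M$ has size $\kappa n/2+o_P(n)$ and rank at most $|S|=\eps n+o_P(n)$. Hence $\eta\Tr\Gamma\ge cn$ with high probability. Each $\eta\Gamma_{kk}$ is at most $1$. For a small constant $c'$, at most $cn/2$ of the $Y(x)_k$ lie below $c'$. So the left side of \eqref{tr2} is at least $cc'n/(4\eta)$. It follows that $1+\omega_0\ge c''/\eta$ for large $n$, with $c''$ independent of $\eta$. By \eqref{tr1},
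\begin{equation}\label{invtrace}
\Tr(F_S^\T F_S+\eta)^{-1}=\frac{|S|-\Tr(M\Gamma)}{\eta}=\frac{\eps n}{\eta(1+\omega_0)}+o_P(n)\le Cn
\end{equation}
with high probability. The case $\kappa=1$ is part 1.

\paragraph{Part 2}
Let $R=\eta(JJ^\T+\eta)^{-1}$. Then $0\preceq R-P\preceq\Id$, and by part 1,
\begin{equation}\label{RP}
\Tr(R-P)\le\eta\Tr(J^\T J+\eta)^{-1}\le C\eta n
\end{equation}
with high probability.

Take $\kappa=1$. For $k\ne l$, the entry $f(M)_{kl}$ is a linear combination of terms $\xi_k^\T\phi_k^\T W\phi_l\xi_l$. It is therefore $\prec n^{-1/2}$, and $\sum_{k\ne l}f(M)_{kl}^4\prec1$. Every symmetric matrix satisfies $\sum_{k,l}A_{kl}^4\le\Tr A^4$. Applying this to $\Gamma-f(M)$ and using \eqref{poly}, we get $\sum_{k\ne l}R_{kl}^4=o_P(n)$. Applying it to $R-P$ and using \eqref{RP}, we get $\sum_{k\ne l}P_{kl}^4\le C\eta n+o_P(n)$. Since $\eta$ is arbitrary, the first claim follows.

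For the diagonal, let $b_k^\T$ be row $k$ of $J$, and let $J_{-k}$ consist of the other rows. The Sherman--Morrison formula gives
\[
R_{kk}=\frac1{1+u_k},\qquad u_k=b_k^\T(J_{-k}^\T J_{-k}+\eta)^{-1}b_k .
\]
Now fix $\kappa\in(2\eps,1)$. If $\theta_k=0$, then $u_k\le b_k^\T(F_S^\T F_S+\eta)^{-1}b_k$. By \eqref{JJ}, the vectors $b_k\sqrt{2/Y(x)_k}$ are restrictions to $S$ of orthonormal vectors. So \eqref{invtrace} yields
\[
\sum_{k:\,\theta_k=0}u_k/Y(x)_k\le Cn
\]
with high probability, where terms with $Y(x)_k=0$ are read as zero. Also $\sum_kY(x)_k\le Cn$. Hence at most $Cn/\sqrt t$ frequencies have both $\theta_k=0$ and $u_k>t$. The $u_k$ are independent of $\theta$. So, with high probability, at most $Cn/\sqrt t$ frequencies in all have $u_k>t$, with a larger $C$.

By \eqref{RP}, $P_{kk}\ge1/(2+2t)$ outside a set of $Cn/\sqrt t+C(1+t)\eta n$ frequencies. Choose $t$ large and then $\eta$ small.

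\paragraph{Part 3}
Take $\kappa=1$. Since $\Tr(M\Gamma)\le n/2$ and $\eps>1/2$, \eqref{tr1} gives $\omega_0\le C$ for large $n$. By \eqref{tr2}, $\sum_kY(x)_k\Gamma_{kk}\le Cn$ with high probability. Also $(Y(x)_k+\eta)\Gamma_{kk}\le1+Y(x)_k\Gamma_{kk}$. By Hadamard's inequality,
\[
\log\det\Gamma\le\sum_k\log\Gamma_{kk}\le\sum_kY(x)_k\Gamma_{kk}-\sum_k\log(Y(x)_k+\eta).
\]
The last sum is at least $-Cn$ with high probability, because the logarithm is integrable under the exponential law. This proves part 3. \qed

\section{Proofs from Section~\ref{sec:entropy}}\label{app:entropy}
Entropies in this appendix are conditional on variables that determine the dimensions involved. We use two standard bounds. First, let $\xi$ have at most $n$ coordinates, and let $\E\|\xi-\xi_0\|^2\le Ct^2n$ for some $\cF$-measurable $\xi_0$. Comparison with a Gaussian density gives
\begin{equation}\label{maxent}
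h(\xi\mid\cF)\le\E[\dim\xi]\log t+Cn .
\end{equation}
Second, $\mu_{\rm c}$ has a bounded density and finite variance. So for $0<t\le1$,
\begin{equation}\label{smooth}
h(x_S\mid\cD,x+tg)\ge\eps n\log t-Cn,\qquad \MI(x;x+tg\mid\cD)\ge\eps n\log(1/t)-Cn .
\end{equation}

\subsection{A Change of Variables}
A \emph{chart} is a pair $\alpha=(A,B)$ with $A\subset H$, $B\subset S$ and $|A|=|B|$. Let $\Delta_\alpha(u)$ be the absolute value of the corresponding minor of $J(u)$, equal to $1$ for the empty chart. By the Cauchy--Binet formula,
\[
\det\big(J_S(u)^\T J_S(u)+t^2\big)=\sum_\alpha t^{2(|S|-|A|)}\Delta_\alpha(u)^2 .
\]
There are at most $4^n$ charts. For each $t>0$ we can thus choose $\alpha$, as a measurable function of $u$ and $S$, so that
\begin{equation}\label{chart}
\begin{aligned}
t^{|S|-|A|}\Delta_\alpha(u)&\ge2^{-n}\det\big(J_S(u)^\T J_S(u)+t^2\big)^{1/2},\\
t^{m-|A|}\Delta_\alpha(u)&\ge2^{-n}\det\big(J_S(u)J_S(u)^\T+t^2\big)^{1/2}.
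\end{aligned}
\end{equation}
The two inequalities are equivalent.

\begin{lemma}\label{lem:bezout}
Let $S$ and $u_{S^c}$ be $\cF$-measurable, and let $u_S$ have finite conditional entropy given $\cF$. Assume that $\E\|u\|^2<\infty$, and choose $\alpha$ as in \eqref{chart}. Then
\[
\Big|\,h\big(Y(u)_A,\,u_{S\setminus B}\,\big|\,\cF,\alpha\big)-h(u_S\mid\cF)-\E\log\Delta_\alpha(u)\Big|\le3n .
\]
\end{lemma}
\begin{proof}
Conditioning on $\alpha$ lowers the entropy of $u_S$ by at most $n\log4$. For fixed $\alpha$, the map $u_S\mapsto(Y(u)_A,u_{S\setminus B})$ has absolute Jacobian determinant $2^{|A|}\Delta_\alpha(u)$. This is nonzero whenever $\alpha$ is chosen. The map has $|A|$ quadratic components and its other components are linear. By B\'ezout's theorem, each point has at most $2^{|A|}$ regular preimages. By the change of variables formula, the entropy of the image is
\[
h(u_S\mid\cF,\alpha)+\E\log\big(2^{|A|}\Delta_\alpha(u)\big)
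\]
minus the conditional Shannon entropy of the preimage. That last entropy lies between $0$ and $\E|A|\log2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
The first bound follows from $\E\|V\|^2\le Cn$.

For the third bound, write $\mathbf Y(X)=Y(x)-Y(x')$. Since $Y$ is quadratic,
\[
2rL(X)V=\mathbf Y(\widetilde X)-\mathbf Y(X)-r^2\mathbf Y(V).
\]
Hence $\E\|L(X)V\|^2\le C(\tau^2/r^2+r^2)n\le Cr^2n$. Given $(X,\cW)$, the second moment matrix of $V$ dominates $\Sigma$, and the bound follows.

For the second bound, put $u=x'+rg'$ and $\cF=(\cD,\cD',x+rg)$. We first show that
\begin{equation}\label{few}
h(u_{S'}\mid\cF)\le\eps n\log r+Cn .
\end{equation}
Compare $Y(u)$ successively with $Y(x')$, $Y(x)$ and $Y(x+rg)$. This gives $\E\|Y(u)-Y(x+rg)\|^2\le Cr^2n$, and $Y(x+rg)$ is $\cF$-measurable. Choose a chart for $(u,S')$ with $t=r$. Apply \eqref{maxent} to $Y(u)_A$ at scale $r$ and to $u_{S'\setminus B}$ at scale $1$. Lemma~\ref{lem:bezout} and \eqref{chart} then give
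\begin{align*}
h(u_{S'}\mid\cF)&\le\E\big[|A|\log r-\log\Delta_\alpha(u)\big]+Cn\\
&\le\eps n\log r-\tfrac12\E\log\det\big(J_{S'}(u)^\T J_{S'}(u)+r^2\big)+Cn .
\end{align*}
The function $\lambda\mapsto\log(\lambda^2+r^2)$ is $(1/r)$-Lipschitz, and $J_{S'}(u)=J'+rJ_{S'}(g')$. By Mirsky's inequality for singular values, replacing $J_{S'}(u)$ by $J'$ changes the log determinant by at most the nuclear norm of $J_{S'}(g')$. This norm has expectation at most $Cn$. Since $r^2\ge\tau$, \eqref{slow} now gives \eqref{few}.

We have $h(u_{S'}\mid\cF,x)\ge h(rg'\mid S')\ge\eps n\log r$. So \eqref{few} implies $\MI(x;u\mid\cF)\le Cn$. Also $\cD'$ has entropy at most $Cn$. Together with \eqref{smooth}, this gives
\[
h(x_S\mid\cW)\ge h(x_S\mid\cD,x+rg)-Cn\ge\eps n\log r-Cn .
\]
On the other hand, $\Cov(x_S\mid\cW)=r^2\Sigma_{11}$, and a Gaussian maximizes entropy at fixed covariance. Therefore
\[
h(x_S\mid\cW)\le\eps n\log r+\tfrac12\E\log\det\Sigma_{11}+Cn .
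\]
Comparing the last two displays proves the second bound. \qed

\subsection{Proof of Proposition~\ref{prop:converse}}
Let $t\in(0,1)$ be a small constant, chosen below, and put $u=x+tg$. The risk is nondecreasing in $\sigma$, so we may assume $\sigma<t$. Let $\cF=(\cD,u)$. Since $y$ and $u$ are conditionally independent given $x$,
\begin{equation}\label{chain}
\MI(x;u\mid y,\cD)=\MI(x;u\mid\cD)-h(y\mid\cD)+h(y\mid\cF).
\end{equation}
We have $h(y\mid\cD)\le Cn$.

To bound the last term, choose a chart for $(x,S)$ with parameter $\sigma/t$. Conditioning further, and using the independence of the noise, gives
\[
h(y\mid\cF)\ge h\big(Y(x)_A\mid\cF,\alpha,x_{S\setminus B}\big)+\E[m-|A|]\log\sigma .
\]
By \eqref{maxent}, $h(x_{S\setminus B}\mid\cF,\alpha)\le\E[|S|-|A|]\log t+Cn$. So Lemma~\ref{lem:bezout}, the chain rule and \eqref{smooth} give
\[
h\big(Y(x)_A\mid\cF,\alpha,x_{S\setminus B}\big)\ge\E\big[|A|\log t+\log\Delta_\alpha(x)\big]-Cn .
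\]
By \eqref{chart} and Proposition~\ref{prop:jacobian}(3), for large $n$,
\[
h(y\mid\cF)\ge m\log t+\tfrac12\E\log\det\big(JJ^\T+\sigma^2/t^2\big)-Cn\ge m\log t-Cn .
\]
Here $C$ does not depend on $\sigma$ or $t$. Substituting in \eqref{chain} and using \eqref{smooth}, we get
\[
\MI(x;u\mid y,\cD)\ge(\eps-\tfrac12)\,n\log(1/t)-Cn .
\]
Fix $t$, depending only on $\mu$, so that the right side is at least $n$.

Let $\widetilde x$ be any estimator, and let $\gamma\in\cG$ attain $\dist(x,\widetilde x)$. Revealing $\gamma$ costs at most $\log(4n)$. The usual bound for a Gaussian channel then gives
\[
n\le\log(4n)+\MI(x;u\mid y,\cD,\gamma)\le\log(4n)+\frac{\E\|x-\gamma\widetilde x\|^2}{2t^2}.
\]
Thus $\liminf_n\mathsf R_n(\sigma)\ge2t^2$. \qed

\section{Proofs from Section~\ref{sec:lownoise}}\label{app:support}
\begin{proof}[Proof of Lemma~\ref{lem:support}]
A rotation of a frequency plane multiplies $\hat v(k)$ by a phase. A reflection replaces it by a phase times $\hat v(-k)$. Hence
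\[
U_{ji}=a(j-i)+b(j+i),
\]
where $a,b\in\R^G$ have disjoint Fourier supports. It follows that $\sum_ia(j-i)b(j+i)=0$ for every $j$, and that $\|a\|^2+\|b\|^2=1$. The hypothesis reads
\begin{equation}\label{leak}
\sum_{i,j}s_i(1-s'_j)\big(a(j-i)+b(j+i)\big)^2=o_P(n).
\end{equation}

\emph{The cross term is small.} Write $s_i=\eps+f(i)$. The constant $\eps$ contributes nothing to the cross term, by the orthogonality just noted. Since $p$ is odd, $(i,j)\mapsto(j-i,j+i)$ is a bijection of $G^2$. So the rest of the cross term is $2a^\T Ab$, where the matrix $A$ is defined by $A_{j-i,\,j+i}=f(i)(1-s_j')$. Expand $\Tr(AA^\T)^2$ and bound the factors that involve $s'$ by $1$. This gives
\[
\|A\|_{op}^4\le n\sum_{u,v\in G}\Big|\sum_if(i)f(i-u)f(i+v)f(i-u+v)\Big| .
\]
For all but $O(n)$ pairs $(u,v)$, the four sites are distinct. Each summand is then centered and is independent of all but $O(1)$ of the others. So the inner sum has $L^2$ norm $O(\sqrt n)$. Consequently $\E\|A\|_{op}^4=O(n^{7/2})$, and the cross term is $o_P(n)$, whatever $a$, $b$ and $S'$ are. Thus \eqref{leak} becomes
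\begin{equation}\label{leak2}
\sum_ha(h)^2\,|(S+h)\setminus S'|+\sum_hb(h)^2\,|(h-S)\setminus S'|=o_P(n).
\end{equation}

\emph{Only one coefficient survives.} Consider the $2n$ sets $S+h$ and $h-S$. The symmetric difference of any two of them has expected size $2\eps(1-\eps)n+O(1)$. By the bounded differences inequality and a union bound, with high probability all these symmetric differences have size at least $cn$. Each of the sets has $|S'|+o_P(n)$ elements. Hence at most one of them has fewer than $cn/8$ elements outside $S'$.

By \eqref{leak2}, a single coefficient of $(a,b)$ carries all but $o_P(1)$ of the unit squared norm. That coefficient is $\pm1+o_P(1)$. With its sign, it defines an element $\gamma\in\cG$, and $\|U-\gamma\|^2=o_P(n)$.
\end{proof}

\end{document}
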